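\documentclass[reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\tv}{\operatorname{tv}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\title{Sharp asymptotics for the diameter and the mixing time of the percolated hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
Let $L_1$ be the giant component of the $d$-dimensional hypercube after bond percolation with $p=c/d$, where $c>1$ is fixed. Anastos, Diskin, Lichev and Zhukovskii proved that the diameter of $L_1$ has order $d$ and that the lazy random walk on $L_1$ has mixing time of order $d^2$. We determine the leading constant in both statements for every $c>1$. We also find the asymptotics of the relaxation time and of the distance between any two given vertices.

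The result on the mixing time rests on two new ingredients: a Poincar\'e-type inequality, which implies that the walk mixes in time $o(d^2)$ from almost every vertex, and a rearrangement inequality, which identifies the traps that hold the walk longest.

\section{Introduction}
Let $Q^d$ be the graph on $\{0,1\}^d$ whose edges are the pairs at Hamming distance one, and let $Q^d_p$ be obtained by keeping each edge independently with probability $p$. We take $p=c/d$ with $c>1$ fixed. Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} proved that \whp\footnote{With probability tending to one as $d\to\infty$.} $Q^d_p$ has a component $L_1$ of linear order. Bollob\'as, Kohayakawa and \L uczak~\cite{BKL92} showed that it covers a proportion $y+o(1)$ of the vertices, where $y=y(c)$ is the survival probability of a Poisson$(c)$ branching process.

The random graph $G(n,c/n)$ is the natural model for comparison. Put $\kappa=-\log(c(1-y))>0$. The giant of $G(n,c/n)$ has diameter $(1/\log c+2/\kappa+o(1))\log n$, see~\cite{FeR,RW}. Its mixing time is $\Theta(\log^2n)$ from the worst starting vertex~\cite{BKW,FR08} and $\Theta(\log n)$ from a typical one~\cite{BLPS}.

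For the hypercube, the question of the diameter goes back to Bollob\'as, Kohayakawa and \L uczak~\cite{BKL94}, and that of the mixing time to Benjamini and Mossel~\cite{BM}. Polynomial bounds were found by Erde, Kang and Krivelevich~\cite{EKK} and improved by Diskin, Erde, Kang and Krivelevich~\cite{DEKK}. Anastos, Diskin, Lichev and Zhukovskii~\cite{ADLZ} then obtained the correct orders, $\Theta(d)$ and $\Theta(d^2)$. Diameter bounds for other regular host graphs appear in~\cite{DKKM}. These results leave the leading constants open. To our knowledge, the constant for the mixing time has not been determined even for $G(n,c/n)$.

We now define our constants. For $x\in[0,1]$ and $t,z>0$, let
\[
\Lambda(x,z)=x\log\sinh z+(1-x)\log\cosh z,\qquad
F(x,t)=\inf_{z>0}\Big\{t\log\frac{ct}{\e z}+\Lambda(x,z)\Big\},
\]
and let $\tau(x)=\sup\{t>0:F(x,t)<0\}$. With $H(x)=-x\log x-(1-x)\log(1-x)$, set
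\[
D(c)=\max_{x\in[0,1]}\Big\{\tau(x)+\frac{\log2+H(x)}{\kappa}\Big\}.
\]
A \emph{profile} is a step function $m:[0,L]\to[1,\infty)$, where $L>0$ is arbitrary. Given a standard planar Brownian motion $W$, define
\[
S_m=2\int_0^L|W_s|^2m(s)\,ds,\qquad \cost(m)=\int_0^LJ(m(s))\,ds,
\]
where $J(s)=(c-1-\log c)s+1+(s-1)\log(1-1/s)$ and $0\log 0=0$. Write $q(S)$ for the upper quartile of $S$, so that $\PP(S>q(S))=1/4$, and set
\[
\mu(c)=\sup\{q(S_m):\cost(m)\le\log2\}\in(0,\infty).
\]
Finally, let $A(c)$ be the area of the region $\{(a,b)\in[0,\infty)^2:a^2+b^2+\e^{-b^2}\le c-\log c\}$.

\begin{theorem}\label{th:main}
Fix $c>1$ and let $p=c/d$. Then \whp{} the following hold for the giant component $L_1$ of $Q^d_p$ and the lazy simple random walk on it.
\begin{enumerate}
\item[(a)] The diameter is $(D(c)+o(1))\,d$.
\item[(b)] The mixing time is $(\mu(c)+o(1))\,d^2$.
\item[(c)] The relaxation time is $\big((\log2)^2/A(c)^2+o(1)\big)\,d^2$.
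\end{enumerate}
\end{theorem}

Taking $z=t$ shows that $F(1/2,t)<t\log c-\log2$. Hence $\tau(1/2)>\log2/\log c$, and the diameter exceeds that of the giant of $G(2^d,c/2^d)$ by a constant factor, for every $c>1$. Also, $\tau$ is non-decreasing and $\tau(x)=x$ for $x\ge\e/c$. For $c\ge2\e$ this gives the closed form $D(c)=\log(2+2\e^{\kappa})/\kappa$. We do not have a closed form for $\mu(c)$.

The function $\tau$ describes the graph metric of $L_1$. Let $h(u,v)$ denote the Hamming distance.

\begin{theorem}\label{th:dist}
Fix $c>1$, let $p=c/d$, and let $u=u(d)$ and $v=v(d)$ be distinct vertices of $Q^d$. Conditionally on $u,v\in L_1$, \whp{} their distance in $L_1$ is $\big(\tau(h(u,v)/d)+o(1)\big)d$.
\end{theorem}

For antipodal vertices and $c>\e$, geodesics of length $d$ were found by Anastos, Diskin, Elboim and Krivelevich~\cite{ADEK}. The counterpart of Theorem~\ref{th:dist} in first-passage percolation is due to Martinsson~\cite{Mar}, following Fill and Pemantle~\cite{FP}.

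Linear-size sets in $L_1$ can have conductance of order $1/d$ (see~\cite{EKK}), so conductance estimates alone cannot give a bound of $o(d^2)$ from any starting vertex. Nevertheless, almost all starting vertices satisfy such a bound.

\begin{theorem}\label{th:typical}
Fix $c>1$ and $\eps>0$, and let $p=c/d$. Then \whp, for all but $o(2^d)$ starting vertices in $L_1$, the lazy random walk is within total variation distance $\eps$ of stationarity after $\eps d^2$ steps.
\end{theorem}

Our arguments need $c$ to be fixed, and they do not address the barely supercritical regime.

\medskip\noindent\textbf{Organisation.}
Section~\ref{s:outline} sketches the proofs and Section~\ref{s:prelim} collects tools. Theorem~\ref{th:dist} is proved in Section~\ref{s:dist}. Section~\ref{s:trees} constructs the trees used in all the lower bounds of Theorem~\ref{th:main}. Section~\ref{s:mix} proves Theorem~\ref{th:typical} and Theorem~\ref{th:main}(b),(c), and Section~\ref{s:diam} proves Theorem~\ref{th:main}(a).

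\section{Outline of the proofs}\label{s:outline}
The quantity $F(x,t)$ is the exponential rate in the first moment bound for paths of length $td$ between vertices at Hamming distance $xd$. To show that this bound is sharp, we run a second moment argument over typical trajectories of a conditioned random walk. The conditioned walk comes from~\cite{Mar}, and our Lemma~\ref{l:sub} plays the role of the criterion given there. The resulting probability $\exp(-d^{3/4})$ is amplified with disjoint subcubes, as in~\cite{ADEK,ADLZ}. The amplified statement holds simultaneously for all pairs of \emph{rich} vertices, which are those whose neighbourhoods grow quickly.

As in $G(n,c/n)$~\cite{RW}, a neighbourhood stays thin for $a$ steps with probability about $\e^{-\kappa a}$. There are about $\e^{(\log2+H(x))d}$ pairs at Hamming distance $xd$, and optimising over $x$ gives $D(c)$.

For the mixing time, we first prove that the walk mixes in time $o(d^2)$ from every rich vertex. The main step is to show that bounded functions of small energy lie close to a space of dimension $2^d/d^3$. This is small enough for a union bound over the sprinkled edges.

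It remains to find how long the walk may need to reach a rich vertex. Every other vertex lies in a trap with $O(d)$ vertices. The exit time from a trap is dominated by a quadratic form in its Gaussian free field, and this form increases in law when we pass to a spanning tree. We then straighten the tree, one branch at a time, without changing its first moment cost or decreasing the upper quartile. The outcome is a path of length $Ld$ carrying about $m(s)$ vertices per unit length at position $sd$. Such a trap appears when $\cost(m)<\log2$, and its exit time is approximately $d^2S_m$ in law.

\section{Preliminaries}\label{s:prelim}
\subsection{Notation}
We write $n=2^d$, $G=Q^d_p$ and $\alpha=c-1-\log c>0$, and call the edges of $G$ \emph{open}. Distances $\dist(u,v)$, balls $B(v,r)$, degrees and external neighbourhoods $N(S)$ refer to $G$. A set $S$ is \emph{connected} if $G[S]$ is. We let $\vol(S)$ be the sum of the degrees in $S$, and $\partial(S)$ the number of open edges leaving $S$. For an edge $uv$, $(\nabla f)^2$ means $(f(u)-f(v))^2$.

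The lazy walk on $L_1$ has transition matrix $P$, second eigenvalue $\lambda_2$ and stationary distribution $\pi$. With $\tv(t)=\max_v\dtv(P^t(v,\cdot),\pi)$, we have $\tmix=\min\{t:\tv(t)\le1/4\}$ and $\trel=1/(1-\lambda_2)$. Implicit constants may depend on $c$ and on other fixed parameters. We omit immaterial roundings.

\subsection{Auxiliary results}
We use three standard counting facts. Any $k$ vertices span at most $\frac k2\log_2k$ edges of $Q^d$ (Harper's inequality~\cite{Har}). A vertex lies in at most $(\e d)^{k-1}$ subtrees of $Q^d$ of order $k$. There are $\ell N^{N-\ell-1}$ forests on $N$ labelled vertices with $\ell$ prescribed roots (Cayley's formula). We also need two results on percolation.

\begin{thm}[\cite{AKS,BKL92}]\label{t:giant}
If $pd\to c>1$, then \whp{} $|L_1|=(y+o(1))n$ and all other components have order $O(d)$.
\end{thm}

\begin{thm}[{\cite[Corollary 6.3]{ADLZ}, extending \cite[Theorem 4]{DEKK}}]\label{t:exp}
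There are constants $K\ge1$ and $\eps_0,\eps_1,\eps_2>0$ such that \whp{} every connected $S\subseteq L_1$ of size $k$ satisfies:
\begin{enumerate}
\item[(a)] $|N(S)|\ge\eps_0k$ if $Kd\le k\le n^{\eps_1}$;
\item[(b)] $\partial(S)\ge\eps_0k/\log d$ if $Kd\le k\le n^{1-\eps_2}$;
\item[(c)] $\partial(S)\ge\eps_0k\log(n/k)/d$ if $n^{1-\eps_2}\le k\le|L_1|/2$.
\end{enumerate}
\end{thm}

From now on, $M=\lceil Kd\rceil$.

\begin{lemma}\label{l:sparse}
The following hold \whp.
\begin{enumerate}
\item[(a)] Every connected $S\subseteq L_1$ has $\vol(S)=O(|S|+d)$.
\item[(b)] Every connected $S$ with $|S|\le M$ spans at most $|S|+d/\sqrt{\log d}$ open edges.
\item[(c)] $\sum_v\deg(v)^2=O(n)$, and at most $n/d^{10}$ vertices have degree above $\log^2d$.
\end{enumerate}
\end{lemma}
\begin{proof}
The expected number of open trees of order $k$ is at most $n(\e c)^k$. A given such tree meets $Ck$ further open edges with probability at most $(\e c/C)^{Ck}$. For large $C$ this proves (a) when $|S|\ge d$, and smaller sets can be enlarged. If $k\le M$, the vertices of the tree span $j=d/\sqrt{\log d}$ further open edges with probability at most $(\e pM\log_2M/j)^j=\e^{-\omega(d)}$, which gives (b). Part (c) follows from the inequalities of Chebyshev and Markov.
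\end{proof}

\begin{lemma}\label{l:J}
Let $a,b\ge0$ satisfy $a^2+b^2+\e^{-b^2}=c-\log c$. Then $J(s)\ge sa^2+b^2$ for all $s\ge1$, with equality if $1-1/s=\e^{-b^2}$. In particular, $\min J=\kappa$ and $J(s)\ge\alpha s$.
\end{lemma}
\begin{proof}
With $u=1-1/s$ and $v=\e^{-b^2}$, the difference equals $s(u\log(u/v)+v-u)\ge0$. The last assertions are the cases $(a^2,b^2)=(0,\kappa)$ and $(\alpha,0)$.
\end{proof}

Thus profiles of bounded cost have bounded length and bounded integral, so $\mu(c)<\infty$. By Brownian scaling, dilating a profile by a factor $\theta$ multiplies its cost by $\theta$ and multiplies $S_m$ by $\theta^2$ in law.

\subsection{Rich vertices and thin neighbourhoods}
Let $r=\lceil d^{0.9}\rceil$, and call $v$ \emph{rich} if $|B(v,r)|\ge\exp(d^{0.85})$. If the component of $v$ has order at least $M$, let $R(v)$ be the largest $a$ with $|B(v,a)|<M$.

\begin{lemma}\label{l:rich}
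The following holds \whp{} for all $v\in L_1$. The ball $B(v,R(v))$ contains a rich vertex, and if $R(v)\le r/2$, then $v$ is rich.
\end{lemma}
\begin{proof}
By Theorem~\ref{t:exp}(a), $|B(v,R(v)+1+j)|\ge\min\{(1+\eps_0)^j,n^{\eps_1}\}$ for all $j\ge 0$. This gives the second claim. For the first, cover $B(v,R(v)+r)$ by the fewer than $M$ balls of radius $r$ centred in $B(v,R(v))$.
\end{proof}

\begin{lemma}\label{l:thin}
Let $u',v'$ be vertices and $0\le a,b<M$. The expected number of $u$ with $R(u)=a$ and $u'\in B(u,a)$ is at most $d^{O(1)}\e^{-\kappa a}$. The expected number of pairs $(u,v)$ with $R(u)=a$ and $R(v)=b$, such that $B(u,a)$ and $B(v,b)$ are disjoint and contain $u'$ and $v'$ respectively, is at most $d^{O(1)}\e^{-\kappa(a+b)}$.
\end{lemma}
\begin{proof}
Take a breadth-first spanning tree $T$ of $B(u,a)$, with generation sizes $Z_0=1,Z_1,\dots,Z_a\ge1$. The edges of $T$ are open, and the edges of $Q^d$ joining a vertex of depth less than $a$ to a vertex outside $T$ are closed. By Harper's inequality, there are at least $d\sum_{i<a}Z_i-O(d\log d)$ edges of the latter kind.

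At most $Md^{|T|-1}\prod_iZ_{i-1}^{Z_i}/Z_i!$ rooted trees in $Q^d$ contain $u'$ and have these generation sizes. To see this, label each generation, choose the parents, choose the vertex sent to $u'$, and embed outwards from it. So the first expectation is at most
\[
d^{O(1)}\sum_{Z_1,\dots,Z_a}\prod_{i=1}^a\e^{-cZ_{i-1}}\frac{(cZ_{i-1})^{Z_i}}{Z_i!}\le d^{O(1)}\,\PP(0<\mathbf Z_a<M),
\]
where $\mathbf Z$ is a Poisson$(c)$ branching process.

Let $\psi_a$ be the $a$-th iterate of $\psi(s)=\e^{c(s-1)}$. The last probability is at most $4(\psi_a(1-1/M)-\psi_a(0))$. The fixed point $1$ of $\psi$ is repelling, and the fixed point $1-y$ is attracting with multiplier $\e^{-\kappa}$. Both orbits therefore enter a small fixed neighbourhood of $1-y$ within $O(\log M)$ steps, and $j$ steps later they are within $O(\e^{-\kappa j})$ of $1-y$. This proves the first bound. For two disjoint trees, apply Harper's inequality to their union, and the sum factorises.
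\end{proof}

Taking $u=u'$ and using Lemma~\ref{l:rich}, we obtain that, for every vertex $u$,
\begin{equation}\label{eq:mostrich}
\PP(u\in L_1\text{ and }u\text{ is not rich})=o(1).
\end{equation}

\section{Distances}\label{s:dist}
\subsection{The first moment}
Let $w_\ell(u,v)$ be the number of walks of length $\ell$ from $u$ to $v$ in $Q^d$, and let $x=h(u,v)/d$. Treating the coordinates separately gives $\sum_\ell w_\ell(u,v)z^\ell/\ell!=\e^{d\Lambda(x,z)}$, as in~\cite{FP}. Hence, for all $\ell\ge1$ and $z>0$,
\begin{equation}\label{eq:walks}
p^\ell w_\ell(u,v)\le\e\ell\exp\Big(\ell\log\frac{p\ell}{\e z}+d\Lambda(x,z)\Big).
\end{equation}
Since $\Lambda(x,z)\le z^2/2$, the choice $z=\sqrt{\ell/d}$ gives, for every $p>0$,
\begin{equation}\label{eq:short}
p^\ell w_\ell(u,v)\le\e\ell\,(p^2d\ell/\e)^{\ell/2}.
\end{equation}
Put $t(x,z)=z\,\partial_z\Lambda(x,z)=z(x\coth z+(1-x)\tanh z)$. This is an increasing bijection from $z\in(0,\infty)$ onto $(x,\infty)$. So, for $t>x$, the infimum defining $F(x,t)$ is attained at the unique $z$ with $t(x,z)=t$.

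\begin{lemma}\label{l:tau}
The function $\tau$ is continuous, with $\max\{x,\e/c^2\}\le\tau(x)<\infty$. Moreover, $F(x,t)<0$ for $0<t<\tau(x)$, and $F(x,t)>0$ for $t>\tau(x)$.
\end{lemma}
\begin{proof}
We have $F=-\infty$ for $t<x$, and $F\le\frac t2\log(c^2t/\e)$ by taking $z=\sqrt t$. Also $F\sim t\log c$ as $t\to\infty$. This gives the bounds on $\tau$.

For $t>x$ and the optimal $z$, we have $\partial_tF=\log(ct/z)$ and $F=t\,\partial_tF-t+\Lambda(x,z)$. Since $\Lambda(x,z)<t(x,z)$, it follows that $\partial_tF>0$ wherever $F\ge0$. If $x>0$, then $F(x,t)\to F(x,x)=x\log(cx/\e)$ and $\partial_tF\to\infty$ as $t\downarrow x$. This proves the statement on signs. Continuity of $\tau$ follows, because $F$ is upper semicontinuous everywhere and continuous on $\{t>x\}$.
\end{proof}

\begin{lemma}\label{l:first}
Fix $\eps>0$, and let $u\ne v$ and $x=h(u,v)/d$. Then $\sum_{\ell\le(\tau(x)-\eps)d}p^\ell w_\ell(u,v)=o(1)$. If $x$ is bounded away from zero, the sum is $\e^{-\Omega(d)}$.
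\end{lemma}
\begin{proof}
Only $\ell\ge h(u,v)$ contribute. For $\ell\le d/c^2$, use~\eqref{eq:short}. For larger $\ell$, use~\eqref{eq:walks} and the fact that $F$ is bounded above by a negative constant on the compact set $\{(x,t):c^{-2}\le t\le\tau(x)-\eps\}$.
\end{proof}

\subsection{The second moment}
Given $u,v$ and $z>0$, flip each coordinate of $u$ at the points of an independent rate-one Poisson process on $[0,z]$, conditioned so that the final vertex is $v$. We call the resulting walk the \emph{bridge}. It equals a given walk of length $\ell$ from $u$ to $v$ with probability
\begin{equation}\label{eq:bridge}
\e^{-d\Lambda(x,z)}z^\ell/\ell!\,.
\end{equation}
Over a time interval of length $w$, the expected number of flips is $d\,t(x,z)w/z$. The expected Hamming displacement over this interval is $d\chi(w)$, where
\[
\chi(w)=x\,\frac{\sinh w\cosh(z-w)}{\sinh z}+(1-x)\,\frac{\sinh w\sinh(z-w)}{\cosh z}.
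\]
For fixed $z$, the function $\chi$ is Lipschitz and $\chi(w)=\Omega(\min\{w,z-w\})$, uniformly in $x$.

\begin{lemma}\label{l:sub}
For $0<w\le z$, we have $\Lambda(\chi(w),w)\le(w/z)\Lambda(x,z)$.
\end{lemma}
\begin{proof}
Write $\Lambda(x,z)=\log\cosh z-x\log\coth z$. By convexity, $\log\cosh w\le(w/z)\log\cosh z$. Since $\chi(w)\ge x\sinh w/\sinh z$, it suffices to show that $w^{-1}\sinh w\,\log\coth w$ is decreasing. Its logarithmic derivative is
\[
\coth w-\frac1w-\frac1{\sinh w\cosh w\,\log\coth w}.
\]
Here $\coth w-1/w<1$. The last denominator is at most $1/2$, by the inequality $\log s\le(s-1/s)/2$ at $s=\coth w$. So the derivative is negative.
\end{proof}

\begin{proposition}\label{p:second}
Fix $\eps>0$ and suppose that $pd\to c$. For large $d$ and all vertices $u,v$,
\[
\PP\big(\dist(u,v)\le(\tau(h(u,v)/d)+\eps)d\big)\ge\exp(-d^{3/4}).
\]
\end{proposition}
\begin{proof}
We prove the lower bound $\exp(-O(d^{2/3}))$ when $h(u,v)\ge d^{0.7}$. For closer pairs, apply this to $u$ and a vertex $v'$ with $h(v,v')=\lceil2d^{0.7}\rceil$. A fixed geodesic from $v'$ to $v$ is open with probability $\exp(-O(d^{0.7}\log d))$, and Harris' inequality completes the argument.

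Passing to a subsequence, assume that $x=h(u,v)/d\to x_0$. Fix $z$ with $\tau(x_0)<t(x_0,z)<\tau(x_0)+\eps/2$. Put $t=t(x,z)$ and $\Phi=t\log(pdt/(\e z))+\Lambda(x,z)$. By Lemma~\ref{l:tau}, $\Phi>0$ for large $d$.

\smallskip\noindent\textbf{Step 1: a family of paths.}
For a large constant $C$, call a walk $\gamma$ of length $\ell$ from $u$ to $v$ \emph{regular} if
\[
|\ell-td|\le Cd^{2/3}\quad\text{and}\quad\big|h(\gamma_i,\gamma_j)-d\chi(z(j-i)/\ell)\big|\le Cd^{2/3}\ \text{ for all }i<j.
\]
The flip count and the displacement over a time interval are sums of $d$ independent variables with bounded exponential moments. Apply Bernstein's inequality to all intervals with endpoints in $(z/d)\mathbb Z$. It shows that \whp{} the $i$-th flip occurs at time $zi/\ell+O(d^{-1/3})$ for all $i$, and that the bridge is regular.

Suppose that $\gamma_i=\gamma_{i+k}$ in a regular walk. Then $\min\{k,\ell-k\}=O(d^{2/3})$. Since $\ell-k\ge h(u,v)\ge d^{0.7}$, we get $k=O(d^{2/3})$. Deleting this loop multiplies~\eqref{eq:bridge} by at least $(td/(2z))^k$. So the expected total length of all loops, on the event of regularity, is at most
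\[
\sum_{2\le k\le O(d^{2/3})}2td\cdot k\,w_k(u,u)\Big(\frac{2z}{td}\Big)^k=O(1),
\]
by~\eqref{eq:short}. Thus, with probability at least $1/2$, the bridge is regular and becomes a path after $O(1)$ steps are erased.

This erasure is $d^{O(1)}$-to-one, does not decrease~\eqref{eq:bridge}, and preserves regularity up to increasing $C$. By the pigeonhole principle, there is a family $\mathcal P$ of regular paths of a common length $\ell$ with $|\mathcal P|\ge d^{-O(1)}\ell!\,z^{-\ell}\e^{d\Lambda(x,z)}$. The number $X$ of open paths in $\mathcal P$ therefore satisfies
\[
\EE X\ge\exp(d\Phi-O(d^{2/3})).
\]

\smallskip\noindent\textbf{Step 2: overlaps.}
Fix $\gamma\in\mathcal P$. We bound $\sum_{\gamma'\in\mathcal P}p^{|E(\gamma')\setminus E(\gamma)|}$. Cut $\gamma'$ at the vertices of $\gamma$, and call the parts which are not edges of $\gamma$ \emph{detours}. A detour of length $k$ has \emph{weight} $p^k$, and it is \emph{short} if $k\le d/c^2$. Between detours, $\gamma'$ follows $\gamma$ in one of two directions.

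By regularity, $O(k+d^{2/3})$ vertices of $\gamma$ lie within Hamming distance $k$ of any vertex of $\gamma$. By~\eqref{eq:short}, the short detours starting at a given vertex have total weight at most
\[
\omega=O(d^{2/3})p+\sum_{2\le k\le d/c^2}O(k+d^{2/3})\,k\Big(\frac{c^2k}{2d}\Big)^{k/2}=O(d^{-1/3}).
\]
Now let $k>d/c^2$ and $w=zk/\ell$. As $\gamma'$ is regular, the ends of a detour of length $k$ are at Hamming distance $d\chi(w)+O(d^{2/3})$. Apply~\eqref{eq:walks} with $w$ in place of $z$, noting that $k/w=\ell/z$ and that $w$ is bounded away from zero. By Lemma~\ref{l:sub}, the possible detours of length $k$ from a given vertex have total weight at most
\[
(\ell+1)\e k\exp\Big(k\log\frac{p\ell}{\e z}+\frac k\ell\,d\Lambda(x,z)+O(d^{2/3})\Big)\le\exp\Big(\frac k\ell\,d\Phi+O(d^{2/3})\Big).
\]
There are $O(1)$ long detours, and their lengths sum to at most $\ell$. We specify $\gamma'$ by the steps at which detours start, the lengths of the long detours, the directions between detours, and finally the detours themselves, in order. As $\Phi>0$, this gives
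\[
\sum_{\gamma'}p^{|E(\gamma')\setminus E(\gamma)|}\le\e^{d\Phi+O(d^{2/3})}\sum_s\binom\ell s(2\omega)^s\le\e^{d\Phi+O(d^{2/3})}.
\]
Hence $\PP(X>0)\ge(\EE X)^2/\EE X^2\ge\exp(-O(d^{2/3}))$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:dist}}
\begin{proposition}\label{p:richdist}
Fix $\eps>0$. Then \whp{} all rich vertices $u,v$ satisfy $\dist(u,v)\le(\tau(h(u,v)/d)+\eps)d$.
\end{proposition}
\begin{proof}
Let $k=\lceil d^{0.8}\rceil$. A set $I$ of $k$ coordinates splits $Q^d$ into $2^k$ subcubes, according to the values on $I$. Say that $I$ \emph{suits} $u$ if at least $d^{2k}$ vertices are joined to $u$ by open paths of length at most $r$ inside the subcube of $u$.

For rich $u$ and $v$, some $I$ suits both. Indeed, choose $N=\lceil\exp(d^{0.85})\rceil$ vertices in each of $B(u,r)$ and $B(v,r)$, together with shortest paths to them. For a uniformly random $I$, any two of these paths avoid the directions in $I$ with probability $\exp(-O(d^{0.7}))$. So for some $I$ this happens for at least $N^2\exp(-O(d^{0.7}))$ pairs, and hence for at least $N\exp(-O(d^{0.7}))\ge d^{2k}$ vertices on each side.

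Now fix $u,v,I$. Expose the subcubes of $u$ and $v$, and suppose that $I$ suits both. Next, expose the edges in the directions of $I$. For any other subcube $Q$, there are $d^{2k}$ disjoint paths of length at most $k$ in these directions, leading from the vertices found near $u$ to $Q$. None of them is open with probability at most $\exp(-d^{2k}p^k)\le\exp(-d^k)$. The same holds for $v$.

So, except with probability $2^{k+1}\exp(-d^k)$, each remaining subcube contains vertices $u_Q\in B(u,r+k)$ and $v_Q\in B(v,r+k)$, chosen without exposing that subcube. We have $h(u_Q,v_Q)=h(u,v)+o(d)$. By Proposition~\ref{p:second} and the continuity of $\tau$, they are joined inside $Q$ by an open path of length at most $(\tau(h(u,v)/d)+\eps/2)d$ with probability at least $\exp(-d^{3/4})$. These events are independent, so all of them fail with probability at most $\exp(-(2^k-2)\e^{-d^{3/4}})$. Both failure probabilities are $o(8^{-d})$, and a union bound over $u,v,I$ finishes the proof.
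\end{proof}

By Theorem~\ref{t:giant} and Harris' inequality, applied to the events that $u$ and $v$ lie in components of order at least $d^2$, we have $\PP(u,v\in L_1)\ge y^2-o(1)$. Theorem~\ref{th:dist} now follows from Lemma~\ref{l:first}, Proposition~\ref{p:richdist} and~\eqref{eq:mostrich}.\qed

\section{Hanging trees}\label{s:trees}
Split $Q^d$ into subcubes $Q_{00},Q_{01},Q_{10},Q_{11}$ by the first two coordinates, and let $e_1$ be the first unit vector. A tree $T\subseteq Q_{10}$ with root $u+e_1$ \emph{hangs at} $u\in Q_{00}$ if the edges of $T$ and the edge $\{u,u+e_1\}$ are open, and all other edges meeting $T$ are closed. This event is independent of the edges inside $Q_{00}$.

Given a profile $m$ on $[0,L]$, put $k=\lceil\sqrt d\rceil$, $\ell=\lceil Ld/k\rceil$ and $N_i=\lceil\ell\,m(iL/k)\rceil$ for $1\le i\le k$. An \emph{$m$-tree} is a tree with a distinguished path on $k\ell$ vertices starting at the root, called the \emph{spine}. We require that the $i$-th block of $\ell$ spine vertices, together with the subtrees attached to it, has $N_i$ vertices.

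\begin{lemma}\label{l:plant}
Fix a profile $m$ and $\eta>0$. There is a family $\mathcal T$ of $m$-trees in $Q_{10}$, rooted at $e_1$, such that $\omega=\sum_{T\in\mathcal T}\PP(T\text{ hangs at }\mathbf 0)$ satisfies
\[
\e^{-d\cost(m)-o(d)}\le\omega\le\e^{-d\cost(m)}.
\]
If $V\subseteq Q_{00}$ is a given set with $|V|\ge\e^{(\cost(m)+\eta)d}$, then \whp{} $T+u$ hangs at $u$ for some $T\in\mathcal T$ and $u\in V$.
\end{lemma}
\begin{proof}
Reserve $k-1$ further coordinates. Use the $i$-th of them only for the spine edge from block $i$ to block $i+1$, so that different blocks lie in different subcubes. Within a block, every new vertex has $d-O(\sqrt d)$ available positions. By Cayley's formula, block $i$ can be built in at least $\ell N_i^{N_i-\ell-1}(d-O(\sqrt d))^{N_i-1}/(N_i-\ell)!$ ways. A tree arises at most $N_k$ times in this way, since only the end of its spine is ambiguous. It hangs with probability at least $(p(1-p)^d)^{\sum N_i}$.

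We have the identity
\begin{equation}\label{eq:cost}
(c\e^{-c})^N\Big(\frac{\e N}{N-\ell}\Big)^{N-\ell}=\exp\big(-\ell J(N/\ell)\big).
\end{equation}
Together with Stirling's formula, it gives $\omega\ge\exp(-\sum_i\ell J(N_i/\ell)-O(\sqrt d\log d))$, which is the lower bound. Discarding trees if necessary gives the upper bound too.

Let $X$ count the pairs $(T,u)$ in the last statement, so that $\EE X=|V|\omega\to\infty$. For two distinct pairs, the events are incompatible if the trees intersect, and independent if the trees are disjoint and non-adjacent in $Q^d$. If they are disjoint and adjacent, Harper's inequality shows that the joint probability is at most $(1-p)^{-O(d\log d)}=d^{O(1)}$ times the product. Each member of $\mathcal T$ has $d^{O(1)}$ translates adjacent to a given tree of order $O(d)$. Thus $\operatorname{Var}X\le(1+d^{O(1)}\omega)\EE X=O(\EE X)$, and Chebyshev's inequality applies.
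\end{proof}

\section{Mixing time}\label{s:mix}
\subsection{A Poincar\'e-type inequality}
\begin{proposition}\label{p:poincare}
Fix $\eps>0$. Then \whp{} every $f:L_1\to[0,1]$ with $\sum_{E(L_1)}(\nabla f)^2\le nd^{-3/2}$ satisfies $\operatorname{Var}_\pi f\le\eps$.
\end{proposition}
\begin{proof}
Fix a small $\delta>0$. Write $G=G_1\cup G'$, where $G_1=Q^d_{(c-\delta)/d}$ and $G'=Q^d_{p'}$ are independent and $p'\ge\delta/d$. Let $Y$ be the vertex set of the giant of $G_1$, so that $Y\subseteq L_1$ \whp. Norms in this proof refer to counting measure on $Y$.

\smallskip\noindent\textbf{Step 1: few small eigenvalues.}
We show that \whp{} the Laplacian $\Delta$ of $G_1[Y]$ has at most $n/d^3$ eigenvalues below $d^{-1/4}$.

Let $\beta>0$ be a small constant. Call a $G_1$-connected set \emph{bad} if its size $s$ lies in $[\log^2d,d^4]$ and at most $\beta s$ edges of $G_1$ leave it. By Harper's inequality, a given vertex lies in a bad set of size $s$ with probability at most
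\[
(\e c)^s\exp\big(-(c-\delta-\beta\log(\e c/\beta)-o(1))s\big)=\e^{-\Omega(s)},
\]
since $\alpha>0$. Let $Z$ consist of the vertices which lie in a bad set or have $G_1$-degree above $\log^2d$. Then \whp{} $|Z|\le2n/d^{10}$.

Every $S\subseteq Y\setminus Z$ with $|S|\le d^4$ has at least $|S|/\log^2d$ boundary edges in $G_1$, as one sees by considering its components. By Cheeger's inequality, every function $w$ supported on such a set satisfies
\begin{equation}\label{eq:FK}
\langle w,\Delta w\rangle\ge\|w\|_2^2/(2\log^6d).
\end{equation}
We now use Nash's argument, in the form found in~\cite{GMT}. Let $\Delta'$ be the principal submatrix of $\Delta$ on $Y\setminus Z$, and let $f_t=\e^{-t\Delta'}\mathbf 1_v$. Then $f_t\ge0$ and $\|f_t\|_1\le1$. As long as $\|f_t\|_2^2\ge4d^{-4}$, the function $w=(f_t-d^{-4})_+$ has support of size at most $d^4$ and satisfies $\|w\|_2^2\ge\|f_t\|_2^2/2$. So~\eqref{eq:FK} gives
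\[
\tfrac{\mathrm d}{\mathrm dt}\|f_t\|_2^2\le-2\langle w,\Delta w\rangle\le-\|f_t\|_2^2/(2\log^6d).
\]
At $t=d^{1/4}$ we obtain $\|f_t\|_2^2\le4d^{-4}$ for every $v$, and hence $\operatorname{Tr}\e^{-2t\Delta'}\le4n/d^4$. Thus $\Delta'$ has $O(n/d^4)$ eigenvalues below $1/t$. By interlacing, $\Delta$ has at most $|Z|$ more.

\smallskip\noindent\textbf{Step 2: comparison with the whole cube.}
For $g:Y\to[0,1]$, let $\bar g$ be its mean and $\mathcal E(g)=\sum_{E(Q^d[Y])}(\nabla g)^2$. We show that, for some constant $C$, \whp{} every such $g$ satisfies
\begin{equation}\label{eq:cube}
\|g-\bar g\|_2^2\le C\mathcal E(g)+o(n).
\end{equation}

Consider a walk $(a,u,v,b)$ in $Q^d$. Take a set $I$ of $\delta d$ coordinates which it does not use. Its translates by the unit vectors $e_j$, $j\in I$, lie in disjoint subcubes with the coordinates in $I$ frozen. For small $\delta$, the graph $G_1$ is supercritical in each of these subcubes. By Theorem~\ref{t:giant} and Harris' inequality, with probability bounded away from zero, all four vertices of a translate lie in components of order at least $d^2$ within its subcube. These events are independent for different $j$, and \whp{} all such components are contained in $Y$.

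By the inequalities of Chernoff and Markov, there is a constant $\beta'>0$ for which \whp{} the following holds outside a set of $n\e^{-\Omega(d)}$ \emph{exceptional} vertices $u$. Every walk $(a,u,v,b)$ has at least $\beta'd$ translates by unit vectors which lie in $Y$. In particular, $u$ has at least $\beta'd$ neighbours in $Y$ in the graph $Q^d$. Let $\hat g(u)$ be the average of $g$ over these neighbours, and put $\hat g=0$ at exceptional vertices. By Jensen's inequality, $\|g-\hat g\|_2^2=O(\mathcal E(g)/d)+o(n)$.

For adjacent non-exceptional $u$ and $v$, the quantity $(\hat g(u)-\hat g(v))^2$ is at most the average of $(g(a)-g(b))^2$ over neighbours $a\in Y$ of $u$ and $b\in Y$ of $v$. Join $a$ to $b$ by the walks
\[
a,\ a+e_j,\ u+e_j,\ v+e_j,\ b+e_j,\ b
\]
which lie in $Y$, and average over $j$. By the Cauchy--Schwarz inequality, each edge of each such walk contributes its $(\nabla g)^2$ with coefficient at most $5(\beta'd)^{-3}$. By symmetry, an edge of $Q^d$ is used by $O(d^3)$ tuples $(a,u,v,b,j)$. Therefore $\sum_{E(Q^d)}(\nabla\hat g)^2=O(\mathcal E(g))+o(n)$. The Laplacian of $Q^d$ has spectral gap $2$, and~\eqref{eq:cube} follows.

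\smallskip\noindent\textbf{Step 3: sprinkling.}
Condition on $G_1$, and consider the span of the eigenvectors of $\Delta$ with eigenvalue below $d^{-1/4}$. Take a $(\sqrt n/d)$-net in its ball of radius $\sqrt n$, and truncate the members to take values in $[0,1]$. By Step~1, we obtain a family $\mathcal G$ of at most $(3d)^{n/d^3}=\e^{o(n/d)}$ functions. By Chernoff's bound for sums of independent $[0,1]$-valued variables and a union bound, \whp
\begin{equation}\label{eq:sprinkle}
\sum_{E(G'[Y])}(\nabla g)^2\ge\frac{\delta^2n}{2Cd}\qquad\text{for all }g\in\mathcal G\text{ with }\mathcal E(g)\ge\frac{\delta n}C.
\end{equation}

Let $f$ be as in the statement. Its restriction to $Y$ is within squared distance $d^{1/4}\cdot nd^{-3/2}$ of the above span. So some $g\in\mathcal G$ has $\|f-g\|_2^2=O(nd^{-5/4})$. By Lemma~\ref{l:sparse}(c),
\[
\sum_{E(G'[Y])}(\nabla g)^2\le2nd^{-3/2}+4\sum_{v\in Y}\deg(v)(f(v)-g(v))^2=O(nd^{-5/4}\log^2d)=o(n/d).
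\]
Hence $\mathcal E(g)<\delta n/C$ by~\eqref{eq:sprinkle}. Now~\eqref{eq:cube} and Theorem~\ref{t:giant} give
\[
\sum_{v\in L_1}(f(v)-\bar g)^2\le\big(\delta+y(c)-y(c-\delta)+o(1)\big)n.
\]
Since $\sum_v\deg(v)^2=O(n)$, the Cauchy--Schwarz inequality gives $\operatorname{Var}_\pi f\le\eps$ when $\delta$ is small enough.
\end{proof}

\subsection{Mixing from rich vertices}
\begin{proposition}\label{p:fast}
Fix $\eps>0$. Then \whp{} every rich vertex $o\in L_1$ satisfies $\dtv(P^{\eps d^2}(o,\cdot),\pi)\le\eps$.
\end{proposition}

Together with~\eqref{eq:mostrich} and Markov's inequality, this proves Theorem~\ref{th:typical}.

\begin{proof}
Fix $\eta>0$ small in terms of $\eps$, and then $\theta>0$ small in terms of $\eta$. Let $\zeta$ be an independent geometric variable on $\{0,1,\dots\}$ with mean $\eta d^2$. Let $\nu$ be the law of the walk from $o$ at time $\zeta$. We first show that $\dtv(\nu,\pi)\le2\eta$, by a level-set argument in the spirit of Fountoulakis and Reed~\cite{FR07}.

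Put $\psi(v)=\nu(v)/\deg(v)$ and $\xi=2/(\eta d^2)$. The identity $\nu+\eta d^2\nu(I-P)=\mathbf 1_o$ reads
\begin{equation}\label{eq:poisson}
\sum_{w\sim v}(\psi(v)-\psi(w))=\xi\,(\mathbf 1_o(v)-\nu(v)).
\end{equation}
Summing over a component of a superlevel set of $\psi$ shows that this component contains $o$. We can therefore order the vertices as $v_1=o,v_2,\dots$, so that $\psi_k=\psi(v_k)$ is non-increasing and all the sets $S_k=\{v_1,\dots,v_k\}$ are connected.

The drops of $\psi$ along the edges leaving $S_k$ are non-negative, and by~\eqref{eq:poisson} they sum to at most $\xi$. In particular, $\psi$ changes by at most $\xi$ along any edge. As $o$ is rich, $\psi_1-\psi_M\le\xi r$.

Write $V_k=\vol(S_k)$ and $k_*=\lfloor\theta n\rfloor$. Then $\psi_{k_*}\le1/k_*$, so
\begin{equation}\label{eq:excess}
\sum_v\deg(v)\big(\psi(v)-1/k_*\big)_+\le\sum_{k<k_*}V_k(\psi_k-\psi_{k+1}).
\end{equation}
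The terms with $k<M$ contribute $O(\xi rd)$, by Lemma~\ref{l:sparse}(a).

We group the other terms into blocks. A block starting at $k$ ends just before the first $k'$ with $V_{k'}>V_k+\partial(S_k)/2$. At least half of the edges leaving $S_k$ end outside $S_{k'-1}$, so $\psi_k-\psi_{k'}\le2\xi/\partial(S_k)$. The block thus contributes at most $3\xi V_k/\partial(S_k)$.

For $k\ge M$, the volume $V_k$ has order $k$. By Theorem~\ref{t:exp}, for $k\in[2^{-j-1}n,2^{-j}n]$ the ratio $\partial(S_k)/V_k$ is $\Omega(\phi_j)$, where $\phi_j=j/d$ if $j\le\eps_2d$ and $\phi_j=1/\log d$ otherwise. Each block starting in this range multiplies the volume by $1+\Omega(\phi_j)$, so there are $O(1/\phi_j)$ of them. Hence~\eqref{eq:excess} is at most
\[
O(\xi)\Big(rd+d\log^2d+\sum_{j\ge\log_2(1/\theta)-1}\frac{d^2}{j^2}\Big)\le\eta
\]
for small $\theta$ and large $d$.

Let $f=\min\{k_*\psi,1\}$. It is a non-decreasing $k_*$-Lipschitz function of $\psi$. Multiplying~\eqref{eq:poisson} by $f(v)$ and summing gives $\sum_{E(L_1)}(\nabla f)^2\le k_*\xi=O(n/d^2)$. By Proposition~\ref{p:poincare}, the measure $\deg(v)f(v)/k_*$ is within $\ell^1$-distance $\eta$ of a multiple of $\pi$. It differs from $\nu$ by the left side of~\eqref{eq:excess}. Hence $\dtv(\nu,\pi)\le2\eta$.

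We pass to a deterministic time by a spectral argument, as in~\cite{Ald,PS}. Let $t=\eps d^2$ and $s=\sqrt\eta\,d^2$, and let $g$ be the indicator of a set. Put $Z=\sum_{j=t-s}^{t-1}|P^j(I-P)g|$. The spectrum of $P$ lies in $[0,1]$, so $\|Z\|_{L^2(\pi)}\le s/(t-s)$. For $k\le s$, we have $P^tg(o)=P^k(P^{t-k}g)(o)$ and $|P^{t-k}g-P^tg|\le\min\{Z,1\}$. Averaging over $k=\zeta$ yields
\[
|P^tg(o)-\pi(g)|\le\PP(\zeta>s)+\nu(\min\{Z,1\})+|\nu(P^tg)-\pi(g)|\le\sqrt\eta+\frac{\sqrt\eta}{\eps-\sqrt\eta}+4\eta\le\eps.\qedhere
\]
\end{proof}

\subsection{Exit times and a rearrangement inequality}
An \emph{exponential sum} is a variable $S=\sum_jg_jE_j$, where the $E_j$ are independent $\mathrm{Exp}(1)$ variables and the coefficients $g_j\ge0$ are summable. We write $g(S)=\max_jg_j$. Diagonalising the covariance shows that $S_m$ and all the Gaussian quadratic forms below are exponential sums. Such a sum has a log-concave density, and hence a log-concave tail. Therefore
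\begin{equation}\label{eq:quart}
\PP(S>\theta q(S))\le4^{-\theta}\ \text{ for }\theta\ge1,\qquad\PP(S>\theta q(S))\ge4^{-\theta}\ \text{ for }\theta\le1.
\end{equation}

Write $S\approx S'$ if $S$ and $S'$ have means $O(d^2)$ and can be realised as quadratic forms in one Gaussian process with $\EE|S-S'|=o(d^2)$. Then $|q(S)-q(S')|=o(d^2)$, by~\eqref{eq:quart}. Also $|g(S)-g(S')|=o(d^2)$. Indeed, the $L^1$ and $L^2$ norms of Gaussian quadratic forms are comparable, so the difference of the two forms has Hilbert--Schmidt norm $o(d^2)$.

For $U\subsetneq L_1$, let $P_U$ and $\Delta_U$ be the principal submatrices on $U$ of $P$ and of the Laplacian of $G$. Let $S(U)$ be the exponential sum whose coefficients are the eigenvalues of $(I-P_U)^{-1}$. Since $I-P_U=\frac12\operatorname{diag}(\deg)^{-1}\Delta_U$, we have in law
\begin{equation}\label{eq:gff}
S(U)=\sum_{v\in U}\deg(v)|\varphi(v)|^2,
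\end{equation}
where $\varphi$ is a planar centred Gaussian field with independent coordinates, each of covariance $\Delta_U^{-1}$.

The domination in the next lemma is known~\cite{Mic}. We include a proof because we also need the case of near equality.

\begin{lemma}\label{l:exit}
Let $|U|=O(d)$, and let $\sigma$ be the exit time from $U$ of the walk started at $o\in U$. There is a coupling with $\EE(\sigma-S(U))_+=O(d)$. If $U$ is a hanging $m$-tree and $o$ is the end of its spine, there is a coupling with $\EE|\sigma-S(U)|=o(d^2)$.
\end{lemma}
\begin{proof}
Let $\Sigma(U)$ be a sum of independent geometric variables on $\{1,2,\dots\}$, whose success probabilities are the eigenvalues of $I-P_U$. Its generating function is $s^{|U|}\det(I-P_U)/\det(I-sP_U)$. Coupling each geometric variable with an exponential one of the same mean gives $\EE|\Sigma(U)-S(U)|\le2|U|$.

Let $\gamma=(\gamma_0,\dots,\gamma_k)$ be the loop erasure of the walk up to time $\sigma$, and put $U_i=U\setminus\{\gamma_0,\dots,\gamma_{i-1}\}$. Decomposing at last visits (see~\cite[Chapter 9]{LL}) and using Cramer's rule,
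\[
\EE[s^\sigma;\gamma]=\prod_{i<k}sP(\gamma_i,\gamma_{i+1})(I-sP_{U_i})^{-1}(\gamma_i,\gamma_i)=s^k\,\frac{\det(I-sP_{U_k})}{\det(I-sP_U)}\prod_{i<k}P(\gamma_i,\gamma_{i+1}).
\]
So, given $\gamma$, adding an independent copy of $\Sigma(U_k)$ to $\sigma$ produces the law of $\Sigma(U)$. This proves the first claim. In the second case, $\gamma$ runs along the spine, and $\EE\Sigma(U_k)=\sum_{v\in U_k}2\deg(v)\dist(v,\gamma)=O(d^{3/2})$.
\end{proof}

A \emph{weighted tree} $\mathsf T$ is a rooted tree on $\{1,\dots,k\}$ in which vertex $i$ carries a length $\ell_i>0$ and a mass $N_i>0$. Write $j\preceq i$ if $j$ lies on the path from the root to $i$, including its ends. For independent standard planar Gaussians $\xi_j$, define
\[
S(\mathsf T)=2\sum_iN_i\Big|\sum_{j\preceq i}\sqrt{\ell_j}\,\xi_j\Big|^2.
\]
A \emph{weighted path} is a weighted tree in which no vertex has two children.

The next lemma is a Faber--Krahn inequality at an intermediate time. For related inequalities on metric graphs at small and large times, see~\cite{BT}.

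\begin{lemma}\label{l:rearr}
For every weighted tree $\mathsf T$, there is a weighted path $\mathsf P$, carrying the same pairs $(\ell_i,N_i)$, such that $q(S(\mathsf P))\ge q(S(\mathsf T))$ and $g(S(\mathsf P))\ge g(S(\mathsf T))$.
\end{lemma}
\begin{proof}
The coefficients of $S(\mathsf T)$ are the eigenvalues of the positive definite matrix $\Gamma=4\sum_j\ell_j\mathbf v_j\mathbf v_j^\top$, where $\mathbf v_j(i)=\sqrt{N_i}\,\mathbf 1_{j\preceq i}$.

Let $a$ and $b$ be siblings with $\|\mathbf v_a\|\le\|\mathbf v_b\|$, and note that $\mathbf v_a\perp\mathbf v_b$. Make $b$ a child of $a$, keeping the subtree below $b$. This increases the sum of the depths, so repeating the move ends in a path. The move adds to $\Gamma$ the matrix
\[
\Gamma'=4\ell_a\big((\mathbf v_a+\mathbf v_b)(\mathbf v_a+\mathbf v_b)^\top-\mathbf v_a\mathbf v_a^\top\big).
\]
Its entries are non-negative, so $g$ does not decrease, by the Perron--Frobenius theorem.

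For $\theta\in[0,1]$, let $S_\theta$ be the exponential sum whose coefficients $g_j(\theta)>0$ are the eigenvalues of $\Gamma+\theta\Gamma'$. Choose these eigenvalues, and orthonormal eigenvectors $\mathbf u_j$, analytically in $\theta$. By the implicit function theorem, it suffices to show that $\partial_\theta\PP(S_\theta>t)>0$ at $t=q(S_\theta)$.

Let $f$ be the density of $S_\theta$. Size-biasing an exponential variable adds an independent copy of it. Hence the derivative of $\PP(S_\theta>t)$ with respect to $g_j$ is
\[
\beta_j=\int_0^\infty g_j^{-1}\e^{-s/g_j}f(t-s)\,ds.
\]
As $g_j'=\langle\mathbf u_j,\Gamma'\mathbf u_j\rangle$, we get
\begin{equation}\label{eq:deriv}
\partial_\theta\PP(S_\theta>t)=4\ell_a\langle\mathbf v_b,\mathbf B(\mathbf v_b+2\mathbf v_a)\rangle,\qquad\text{where }\mathbf B=\sum_j\beta_j\mathbf u_j\mathbf u_j^\top.
\end{equation}
We claim that
\begin{equation}\label{eq:beta}
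\tfrac34f(t)\le\beta_j\le\tfrac74f(t)\qquad\text{for all }j.
\end{equation}
Given this, $\|\mathbf B-\frac54f(t)I\|\le\frac12f(t)$. Since $\|\mathbf v_b+2\mathbf v_a\|\le\sqrt5\,\|\mathbf v_b\|$, the inner product in~\eqref{eq:deriv} is at least $(\frac54-\frac{\sqrt5}2)f(t)\|\mathbf v_b\|^2>0$, as required.

To prove~\eqref{eq:beta}, rescale time so that $f(t)=1/4$. The hazard rate $f(s)/\PP(S_\theta>s)$ then equals $1$ at $s=t$. It is non-decreasing by log-concavity, and it is at most $1/g_j$ by lack of memory. So $\lambda=1/g_j\ge1$. The function $\psi(s)=f(t-s)/f(t)$ on $[0,\infty)$ is log-concave, with $\psi(0)=1$ and $\int\psi=3$. Monotonicity of the hazard rate gives $\psi(s)\le\e^s$. We must estimate $\beta_j/f(t)=\int\lambda\e^{-\lambda s}\psi(s)\,ds$.

The difference $\psi(s)-\e^{-s/3}$ has integral zero and changes sign at most once, from positive to negative. Hence $\beta_j/f(t)\ge\lambda/(\lambda+1/3)\ge3/4$.

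In the other direction, $\int_0^{\log4}\e^s\,ds=3$, so $\beta_j/f(t)\le\int_0^{\log4}\lambda\e^{(1-\lambda)s}\,ds$. For $\lambda\ge7/3$, this is at most $\lambda/(\lambda-1)\le7/4$. For $1\le\lambda\le7/3$, the inequality $(1-\e^{-u})/u\le2/(2+u)$ bounds it by
\[
\frac{2\lambda\log4}{2+(\lambda-1)\log4}.
\]
This expression increases with $\lambda$ and is less than $1.7$ at $\lambda=7/3$.
\end{proof}

\subsection{The shape of traps}
The following choice of traps adapts Vir\'ag's isolated sets~\cite{Vir}.

\begin{lemma}\label{l:trap}
The following holds \whp. Every vertex $o\in L_1$ which is not rich lies in a connected set $U$ such that $|U|<M$, $\partial(U)=O(\sqrt d)$, and all vertices of $N(U)$ are rich.
\end{lemma}
\begin{proof}
Let $\beta=d^{-1/2}$. Among the empty set and the connected sets containing $o$ with at most $2M$ vertices, let $U$ maximise $\beta\vol(U)-\partial(U)$. Then $\partial(U)\le\beta\vol(U)=O(\sqrt d)$ by Lemma~\ref{l:sparse}(a). So $|U|<M$ by Theorem~\ref{t:exp}(a).

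Let $v\in N(U)$, or let $v=o$ if $U$ is empty. Let $B_j$ be the ball of radius $j$ around $v$ in $G-U$. As long as $|B_j|<M$, the set $U\cup B_j$ is among the candidates. By maximality, at least $\beta\vol(B_j)$ open edges go from $B_j$ to the complement of $U\cup B_j$. Thus $\vol(B_{j+1})\ge(1+\beta)\vol(B_j)$, while $\vol(B_j)\le dM$. It follows that $R(v)=O(\sqrt d\log d)$, and $v$ is rich by Lemma~\ref{l:rich}. In particular, $U$ is not empty.
\end{proof}

A \emph{decomposition} of a rooted tree $T$ of order $O(d)$ is a partition into $O(\sqrt d)$ \emph{pieces} of the following form. Piece $i$ consists of a downward path on $\ell_i=O(\sqrt d)$ vertices, ending at a vertex $b_i$, together with attached subtrees of order $O(\sqrt d)$ each. The first path starts at the root, and every other path starts at a child of some $b_j$. If $N_i$ is the order of piece $i$, then the pieces form a weighted tree $\mathsf T$.

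The blocks of an $m$-tree form a decomposition. For a general $T$, take the subtree formed by the root and the vertices with more than $\sqrt d$ descendants. It has $O(\sqrt d)$ leaves. Cutting it below every branching vertex, and after every $\sqrt d$ further steps, gives the paths of a decomposition.

\begin{lemma}\label{l:coarse}
Let $U\subseteq L_1$ be connected, with $|U|=O(d)$ and $\vol(U)\le2|U|+o(d)$. Let $T$ be a spanning tree of $G[U]$, rooted at an end of an open edge leaving $U$, and let $\mathsf T$ come from a decomposition of $T$.
\begin{enumerate}
\item[(a)] There is an exponential sum $S'\approx S(\mathsf T)$ whose ordered coefficients dominate those of $S(U)$. If $T$ is a hanging tree, then $S'=S(U)$.
\item[(b)] If the pairs $(\ell_i,N_i)$ are arranged into a weighted path $\mathsf P$, then $S(\mathsf P)\approx d^2S_m$, where $m$ takes the values $N_i/\ell_i$ on consecutive intervals of lengths $\ell_i/d$.
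\end{enumerate}
\end{lemma}
\begin{proof}
In~\eqref{eq:gff}, keep the weights $\deg(v)$, but delete from $\Delta_U$ all edges except those of $T$ and the chosen edge at the root. Call the resulting form $S'$. Deleting edges decreases $\Delta_U$ as a quadratic form, so the coefficients increase. For a hanging tree, nothing is deleted.

The new field $\varphi$ has independent standard Gaussian increments along the retained edges. In particular, $2\sum_iN_i|\varphi(b_i)|^2$ has the law of $S(\mathsf T)$. For $v$ in piece $i$, the Cauchy--Schwarz inequality gives $\EE\big||\varphi(v)|^2-|\varphi(b_i)|^2\big|=O(d^{3/4})$. Moreover, $\EE|\varphi(b_i)|^2=O(d)$ and $\sum_i|\vol(\text{piece }i)-2N_i|=o(d)$. This proves (a).

For (b), realise the field on $\mathsf P$ as $W$ at the times $\ell_1+\dots+\ell_i$. Then use the same $O(d^{3/4})$ estimate within each interval, followed by Brownian scaling.
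\end{proof}

Let $\rho=\sup\{g(S_m):\cost(m)\le\log2\}$ and $\mu=\mu(c)$.

\begin{proposition}\label{p:traps}
Fix $\eps>0$. Then \whp{} every set $U$ from Lemma~\ref{l:trap} satisfies
\[
\EE S(U)=O(d^2),\qquad q(S(U))\le(1+\eps)\mu d^2,\qquad g(S(U))\le(1+\eps)\rho d^2.
\]
\end{proposition}
\begin{proof}
We first estimate the cost of a trap. Fix a weighted tree $\mathsf T$ with $O(\sqrt d)$ vertices and integer weights $\ell_i\le N_i$, where $N=\sum_iN_i<M$. There are $\e^{o(d)}$ choices for $\mathsf T$. By Cayley's formula, the number of rooted trees in $Q^d$ with a decomposition giving $\mathsf T$ is at most
\[
n\,d^{N-1}\prod_i\frac{N_i^{N_i-\ell_i}}{(N_i-\ell_i)!}.
\]
Such a tree is open with probability $p^{N-1}$. By Harper's inequality, $Nd-O(d\log d)$ edges of $Q^d$ leave its vertex set. The probability that only $O(\sqrt d)$ of them are open is at most $\e^{-cN+o(d)}$. By~\eqref{eq:cost}, the expected number of trees with both properties is at most $n\exp(-\sum_i\ell_iJ(N_i/\ell_i)+o(d))$. So, for any fixed $\delta>0$, \whp{} all the weighted trees which arise from traps satisfy
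\[
\sum_i\ell_iJ(N_i/\ell_i)\le(1+\delta)d\log2.
\]

By Lemma~\ref{l:sparse}(b), every trap satisfies the hypotheses of Lemma~\ref{l:coarse}. Apply Lemma~\ref{l:coarse}(a), Lemma~\ref{l:rearr} and Lemma~\ref{l:coarse}(b), in this order. We obtain $\EE S(U)=O(d^2)$, and a profile $m$ with $\cost(m)\le(1+\delta)\log2$ such that
\[
q(S(U))\le d^2q(S_m)+o(d^2),\qquad g(S(U))\le d^2g(S_m)+o(d^2).
\]
By dilation, $q(S_m)\le(1+\delta)^2\mu$ and $g(S_m)\le(1+\delta)^2\rho$. Now take $\delta$ small.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}(b) and (c)}
\noindent\textbf{Upper bounds.}
Fix $\eps>0$. On leaving its trap, the walk is at a rich vertex. Combine the strong Markov property, Lemma~\ref{l:exit} and Proposition~\ref{p:fast}, applied with an arbitrarily small constant. We obtain that \whp, for all $t$,
\begin{equation}\label{eq:tv}
\tv(t+\eps d^2)\le\max_U\PP(S(U)>t)+o(1),
\end{equation}
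where $U$ ranges over the traps. For $t=(1+\eps)^2\mu d^2$, the maximum is at most $4^{-1-\eps}$, by Proposition~\ref{p:traps} and~\eqref{eq:quart}. Hence $\tmix\le(\mu+o(1))d^2$.

Next, let $\theta=1/((1+\eps)^2\rho d^2)$. By Proposition~\ref{p:traps},
\[
\EE\e^{\theta S(U)}=\prod_j(1-\theta g_j)^{-1}\le\exp\Big(\frac{\theta\,\EE S(U)}{1-\theta g(S(U))}\Big)\le C
\]
for a constant $C=C(c,\eps)$. We always have $\lambda_2^t\le2\tv(t)$, see~\cite[Chapter 12]{LPW}. So~\eqref{eq:tv} gives $\lambda_2^{(s+\eps)d^2}\le3C\e^{-\theta sd^2}$ for every fixed $s>0$. Letting $s\to\infty$ and then $\eps\to0$ shows that $\trel\le(\rho+o(1))d^2$.

\smallskip\noindent\textbf{Lower bounds.}
Fix a profile $m$ with $\cost(m)<\log2$, and expose $Q_{00}$. Its giant has $\Omega(n)$ vertices and is \whp{} contained in $L_1$. By Lemma~\ref{l:plant}, \whp{} an $m$-tree $U$ hangs at one of these vertices.

The step function which Lemma~\ref{l:coarse}(b) associates with the blocks of $U$ converges to $m$ in $L^1$. So that lemma gives $q(S(U))=(q(S_m)+o(1))d^2$ and $g(S(U))=(g(S_m)+o(1))d^2$.

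Start the walk at the end of the spine. Then $\tv(t)\ge\PP(\sigma>t)-\pi(U)$ and $\pi(U)=o(1)$. By Lemma~\ref{l:exit} and~\eqref{eq:quart}, $\tmix\ge(q(S_m)-o(1))d^2$. Using the top eigenfunction of $P_U$ as a test function gives $\trel\ge(1-\pi(U))\,g(S(U))$. By dilation, the suprema over profiles with $\cost(m)<\log2$ are $\mu$ and $\rho$. This proves (b), and shows that $\trel=(\rho+o(1))d^2$.

\smallskip\noindent\textbf{The value of $\rho$.}
By the variational formula for the top eigenvalue of the Brownian covariance,
\[
g(S_m)=4\sup_{f(0)=0}\frac{\int_0^Lmf^2}{\int_0^L(f')^2}.
\]
We may take $f$ non-decreasing, with $f(L)=\sqrt\alpha$. For $a\in[0,\sqrt\alpha]$, let $b(a)\ge0$ solve the equation in Lemma~\ref{l:J}, so that $A=A(c)=\int_0^{\sqrt\alpha}b(a)\,da$.

If $\cost(m)\le\log2$, that lemma gives $\int mf^2+\int b(f)^2\le\log2$. Also,
\[
A^2=\Big(\int b(f)f'\Big)^2\le\int b(f)^2\int(f')^2.
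\]
Hence $g(S_m)\le4A^{-2}\sup_f\int mf^2\int b(f)^2\le(\log2/A)^2$.

Conversely, solve $f'=b(f)$ with $f(0)=0$ until $f$ reaches $\sqrt\alpha$, and put $m=1/(1-\e^{-b(f)^2})$. Near $\sqrt\alpha$, the function $b(a)$ has order $(\sqrt\alpha-a)^{1/4}$. So the interval is finite and $m$ is integrable. Differentiating the equation for $b$ gives $ma\,da=-b\,db$, and therefore
\[
\int mf^2=\int b(f)^2=\int(f')^2=A.
\]
Equality holds in Lemma~\ref{l:J}, so the cost is $2A$, while $4\int mf^2/\int(f')^2=4$. Dilating by $\log2/(2A)$ and approximating by step functions gives $\rho\ge(\log2/A)^2$. This proves (c).\qed

\section{Diameter}\label{s:diam}
\begin{proof}[Proof of Theorem~\ref{th:main}(a)]
Fix a small $\eps>0$.

\smallskip\noindent\textbf{Upper bound.}
There are at most $\e^{(\log2+H(x))d}$ ordered pairs at Hamming distance $xd$. By Lemma~\ref{l:thin} and Markov's inequality, \whp{} both of the following hold.
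\begin{itemize}
\item Every $u\in L_1$ has $\kappa R(u)\le(\log2+\eps)d$.
\item If $u,v\in L_1$ and the balls $B(u,R(u))$ and $B(v,R(v))$ are disjoint, then for all $u'$ in the first and $v'$ in the second,
\[
\kappa(R(u)+R(v))\le\big(\log2+H(h(u',v')/d)+\eps\big)d.
\]
\end{itemize}
Let $u,v\in L_1$. If their balls meet, then $\dist(u,v)\le2(\log2+\eps)d/\kappa\le(D(c)+O(\eps))d$. Otherwise, choose rich vertices $u'$ and $v'$ in the two balls by Lemma~\ref{l:rich}, and let $x=h(u',v')/d$. Proposition~\ref{p:richdist} gives
\[
\dist(u,v)\le R(u)+R(v)+(\tau(x)+\eps)d\le(D(c)+O(\eps))d.
\]

\smallskip\noindent\textbf{Lower bound.}
Fix $x\in(0,1)$ at which the expression defining $D(c)$ is at least $D(c)-\eps$. Call two vertices of $Q_{00}$ \emph{partners} if their Hamming distance is $\lfloor xd\rfloor$. Let $L_0$ be the giant of $G[Q_{00}]$.

For fixed $k$, consider the events that given vertices lie in components of $G[Q_{00}]$ of order at least $k$. They are independent for vertices at pairwise Hamming distance above $2k$. Their probability tends to $y$ as $d\to\infty$ and then $k\to\infty$. By Theorem~\ref{t:giant}, they approximate membership in $L_0$ in the same limit. By Chebyshev's inequality, \whp{} a proportion $y^2+o(1)$ of all pairs of partners lie in $L_0$. So \whp{} there is a set $V\subseteq L_0$ of $\Omega(n)$ vertices, each with $\e^{H(x)d-o(d)}$ partners in $L_0$.

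By Lemma~\ref{l:first}, there is $\delta>0$ such that, for all partners $u,v$,
\[
\sum_{\ell\le(\tau(x)-\eps)d}p^\ell w_\ell(u,v)\le\e^{-\delta d}.
\]
Fix $0<\eta<\min\{\delta/3,\eps,H(x)\}$. Let $m$ and $m'$ be constant profiles, with value the minimiser of $J$, and with lengths $(\log2-\eta)/\kappa$ and $(H(x)-\eta)/\kappa$. By Lemma~\ref{l:J}, their costs are $\log2-\eta$ and $H(x)-\eta$. Take the families $\mathcal T$ in $Q_{10}$ and $\mathcal T'$ in $Q_{01}$ which Lemma~\ref{l:plant} provides for them, exchanging the first two coordinates in the second case.

The edges inside $Q_{00}$, the edges meeting $Q_{10}$ and the edges meeting $Q_{01}$ form disjoint sets. Expose them in this order and apply Lemma~\ref{l:plant} twice. We find \whp{} a translate of a tree in $\mathcal T$ hanging at some $u\in V$, and then a translate of a tree in $\mathcal T'$ hanging at a partner $v\in L_0$ of $u$.

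A path from $u$ to $v$ uses no edge meeting either hanging tree. So the expected number of such configurations with $\dist(u,v)\le(\tau(x)-\eps)d$, over all pairs of partners, is at most
\[
\e^{(\log2+H(x))d}\cdot\e^{-(\log2-\eta)d}\cdot\e^{-(H(x)-\eta)d}\cdot\e^{-\delta d}=o(1).
\]
Hence \whp{} the ends of the two spines lie in $L_1$ and are at distance at least
\[
\Big(\tau(x)-\eps+\frac{\log2+H(x)-2\eta}\kappa\Big)d\ge(D(c)-O(\eps))d.
\]
As $\eps$ was arbitrary, the proof is complete.
\end{proof}

\end{document}
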